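\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\numberwithin{equation}{section}

\begin{document}
\title[Growth and wandering domains]{Growth and wandering domains of uniformly
quasiregular maps of transcendental type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that in every dimension uniformly quasiregular maps of
transcendental type can have any upper rate of growth, however slow, and can
have hollow wandering domains of the kind found by Baker for entire functions.
The Julia sets of the maps constructed have locally finite measure in
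codimension one.
\end{abstract}
\maketitle

\section{Introduction}
A quasiregular map $f\colon\R^d\to\R^d$ is of \emph{transcendental type} if
$\infty$ is an essential singularity, and it is \emph{$K$-uniformly
quasiregular} if all its iterates $f^n$ have dilatation at most $K$; see
section~\ref{quasi}. Maps with both properties are the closest relatives in
$\R^d$ of transcendental entire functions. Their \emph{Fatou set} is the
largest open set on which the iterates are normal, and the \emph{Julia set}
$J(f)$ is its complement. Bergweiler, Fletcher and Nicks~\cite{BFN} noted
that no such map was known for $d\geq 3$, and we are not aware of a published
example. Iteration theory in this setting has therefore been developed for
maps whose iterates may have unbounded dilatation~\cite{BDF,BFN,BN}.

We show that a uniform bound on the dilatation places no restriction on the
upper growth of the maximum modulus $M(r,f)=\max_{|x|=r}|f(x)|$. Every
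quasiregular map of transcendental type satisfies
$\log M(r,f)/\log r\to\infty$; see~\cite{Bergweiler}. Drasin and
Sastry~\cite{DS} constructed quasiregular maps for which this limit is
approached arbitrarily slowly, and Burkart, Fletcher and Nicks~\cite{BuFN}
gave another construction of slowly and of rapidly growing maps in $\R^3$.
Neither construction provides a bound for the dilatation of the iterates.

\begin{theorem}\label{thm1}
For every $d\geq2$ there exists $K$, depending only on $d$, with the following
property. If $\Phi\colon[1,\infty)\to(0,\infty)$ satisfies
$\Phi(r)/\log r\to\infty$ as $r\to\infty$, then there is a $K$-uniformly
quasiregular map $f\colon\R^d\to\R^d$ of transcendental type such that
\begin{equation}\label{1a}
\frac13\leq\limsup_{r\to\infty}\frac{\log M(r,f)}{\Phi(r)}\leq 1.
\end{equation}
If $\Phi$ is increasing, there is also such a map with
$\log M(r,f)\geq\Phi(r)$ for all large~$r$ in place of~\eqref{1a}.
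\end{theorem}

No regularity of $\Phi$ is needed for~\eqref{1a}. In particular, every order
in $[0,\infty]$ occurs, and so does arbitrarily slow growth.

The dynamics of these maps can be described completely. Recall that the
\emph{escaping set} $I(f)$ consists of the points $x$ with $f^n(x)\to\infty$.
The \emph{fast escaping set} $A(f)$ consists of those $x$ for which there is
$l\in\N$ with $|f^{n+l}(x)|\geq M^n(R,f)$ for all $n\in\N$. Here $M^n$ is the
$n$-th iterate of $r\mapsto M(r,f)$, and $R$ is any number with
$M^n(R,f)\to\infty$; see~\cite{BDF}. A component of the Fatou set is a
\emph{wandering domain} if its forward images lie in pairwise distinct
components. A domain is \emph{hollow} if its complement has a bounded
component.

The first wandering domains, found by Baker~\cite{Baker}, were hollow ones.
Bishop~\cite{Bishop} later used such domains to obtain a transcendental entire
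function whose Julia set has locally finite length. For quasiregular maps
without a uniform bound, hollow components were studied by Nicks and
Sixsmith~\cite{NS}, and bounded ones were first constructed, for $d=3$,
in~\cite{BuFN}. The following result gives analogues of the theorems of Baker
and Bishop for uniformly quasiregular maps in all dimensions. We write
$\cH^{d-1}$ for $(d-1)$-dimensional Hausdorff measure.

\begin{theorem}\label{thm2}
The maps in Theorem~\ref{thm1} can be chosen such that
\begin{enumerate}
\item[(i)] every component of the Fatou set is a bounded wandering domain
contained in $A(f)$, and infinitely many of them are hollow;
\item[(ii)] $J(f)=\partial A(f)=\partial I(f)$;
\item[(iii)] $J(f)$ contains arbitrarily large spheres centred at $0$, and
\[
\cH^{d-1}(J(f)\cap B(0,R))\leq CR^{d-1}\quad\text{for all } R>0,
\]
with $C$ depending only on $d$.
\end{enumerate}
\end{theorem}

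Thus $J(f)$ has Hausdorff dimension $d-1$, the least value possible when the
Fatou set has a bounded component. The equation $J(f)=\partial A(f)$ was
proved in~\cite{BFN} for quasiregular maps satisfying
$\log\log M(r,f)/\log\log r\to\infty$. The slowly growing maps of
Theorem~\ref{thm1} lie outside the range of that result.

Our maps coincide with Mayer's power maps~\cite{Mayer} except in thin shells,
across which the degree increases. The interpolation in the shells is the one
given for $d=3$ in~\cite{BuFN}, following planar work of Burkart and
Lazebnik~\cite{BL}. Its extension to higher dimensions was left open
in~\cite{BuFN} and is carried out in Lemma~\ref{interp}. Most of each shell is
mapped into a sequence of rings which never meets a shell again. This idea
comes from the planar surgery of Kisaka and Shishikura~\cite{KS} and from the
conformal traps of Iwaniec and Martin~\cite{IM}. A uniformly quasiregular map
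of finite degree obtained by joining two power maps in $S^3$ was recently
given by Fletcher and Martin~\cite{FM}.

For an entire map a trap of this kind is not enough. Each shell contains zeros
of $f$, and a neighbourhood of such a zero covers all the earlier shells, so
orbits can return to the shells infinitely often. In the plane this is
harmless, as the map may be taken conformal near its zeros. For $d\geq3$ the
power maps are not conformal, and every return adds to the dilatation. The new
ingredient is that the returning points lie in a family of well separated
balls, on all of which the distortion can be cancelled at once. After this
correction, at most two steps of any orbit contribute to the dilatation.

\section{Quasiregular maps}\label{quasi}
Our reference for the basic theory is~\cite{Rickman}. For an invertible linear
map $P$ let $|P|$ be its norm, and put $\ell(P)=1/|P^{-1}|$ and
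$H(P)=|P|/\ell(P)$. Then $H(P_1P_2)\leq H(P_1)H(P_2)$, and $H(P)=1$ precisely
when $P$ is conformal. A continuous map $f\in W^1_{d,\mathrm{loc}}$ is
\emph{quasiregular} with \emph{dilatation} at most $K$ if its Jacobian
determinant $J_f$ satisfies
\[
|Df|^d\leq KJ_f\quad\text{and}\quad J_f\leq K\ell(Df)^d\quad\text{a.e.}
\]
This holds with $K=H_0^{d-1}$ if $J_f>0$ and $H(Df)\leq H_0$ a.e. A
non-constant quasiregular map is open and differentiable a.e., and the
preimage of a null set under it is a null set. All maps built below are
locally Lipschitz.

We denote by $B(a,r)$ the open ball of radius $r$ about $a$, and by $C$
constants which depend only on $d$ and may change from line to line. We call a
map \emph{piecewise smooth} if it is a smooth local diffeomorphism outside a
closed null set.

We use the following Zorich map. Write $x=(x',x_d)$, let $\|\cdot\|$ be the
maximum norm on $\R^{d-1}$, and put
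\[
\nu(x)=\|x'\|+|x_d|,\qquad \pi(x)=\frac{\nu(x)}{|x|}\,x,\qquad \pi(0)=0.
\]
Then $\pi$ is bi-Lipschitz and $|\pi(x)|=\nu(x)$. With $Q=[-1,1]^{d-1}$ define
\[
Z(u,t)=e^t\,\pi(u,1-\|u\|)\quad\text{for }(u,t)\in Q\times\R.
\]
The sides of $Q\times\R$ are mapped into $\Pi=\{x_d=0\}$. Reflecting in the
hyperplanes $\{u_i=n\}$, $n$ odd, and correspondingly in $\Pi$, we obtain a
quasiregular map $Z$ of $\R^d$ onto $\R^d\setminus\{0\}$ with $|Z(u,t)|=e^t$.
Let $G$ be the group of products of an even number of the reflections in the
hyperplanes $\{u_i=n\}$. Then $Z(a)=Z(a')$ if and only if $a'\in Ga$. If $E$
is a power of $3$ and $\sigma\in\R$, then
\begin{equation}\label{2a}
\Lambda G\Lambda^{-1}\subset G\quad\text{for }\Lambda(u,t)=(Eu,Et+\sigma).
\end{equation}

Let $\cW$ be the union of the hyperplanes on which some $u_i$, or some
$u_i\pm u_k$ with $i\neq k$, is an integer. It is $G$-invariant, and
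$\Lambda(\cW)\subset\cW$ for $\Lambda$ as in~\eqref{2a}. On each component of
$\R^d\setminus\cW$ the map $Z$ is smooth, injective and sense-preserving, with
\begin{equation}\label{2b}
C^{-1}e^t\leq \ell(DZ)\leq|DZ|\leq Ce^t\quad\text{and}\quad|D^2Z|\leq Ce^t.
\end{equation}

The next lemma makes a smooth map conformal near a point.

\begin{lemma}\label{straight}
For $C_0\geq1$ there are $\eta\in(0,1)$ and $C_1$, depending only on $C_0$
and $d$, with the following property. Let $h\colon B(a,r)\to\R^d$ be smooth
with $J_h>0$, and suppose that, for some $\lambda>0$,
\[
\lambda/C_0\leq\ell(Dh)\leq|Dh|\leq C_0\lambda\quad\text{and}\quad
|D^2h|\leq C_0\lambda/r.
\]
Then there is a diffeomorphism $\psi$ of $B(a,r)$, equal to the identity
outside $B(a,r/2)$, such that $|D\psi|,|D\psi^{-1}|\leq C_1$ and
\[
h(\psi(x))=h(a)+\lambda(x-a)\quad\text{for }x\in B(a,\eta r).
\]
\end{lemma}

\begin{proof}
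We may assume that $a=h(a)=0$ and $r=\lambda=1$. All bounds in this proof
depend only on $C_0$ and $d$. The map $h$ has a local inverse $g$ with
$g(0)=0$ and bounded second derivative on a ball of definite radius. By polar
decomposition there is a smooth path $P(s)$ of matrices with positive
determinant such that $P(s)=Dg(0)$ for $s\leq0$, $P(s)$ is the identity for
$s\geq1$, and $P$, $P^{-1}$, $P'$ are bounded. Let $\chi$ be a smooth function
supported in $B(0,1)$ and equal to $1$ on $B(0,1/2)$. Put
\[
\psi(x)=P\Big(\varepsilon\log\frac{|x|}{\delta}\Big)x
+\chi\Big(\frac x\delta\Big)\big(g(x)-Dg(0)x\big).
\]
Then $D\psi(x)=P(\varepsilon\log(|x|/\delta))+O(\varepsilon+\delta)$. Choose
first $\varepsilon$ and then $\delta$ small, with
$\delta e^{1/\varepsilon}\leq1/2$. Then $\psi$ is a local diffeomorphism of
$\R^d$, with $D\psi$ and its inverse bounded, and it is the identity for
$|x|\geq1/2$. Hence it is a diffeomorphism. Since $\psi=g$ on $B(0,\delta/2)$,
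we can take $\eta=\delta/2$.
\end{proof}

\section{Interpolation of power maps}\label{power}
The first result interpolates between $Z(a)$ and $Z(3a)$.

\begin{lemma}\label{interp}
There are $r_0\in(0,1)$ and a $G$-invariant Lipschitz map
$T\colon\R^{d-1}\times[0,1]\to\overline{B}(0,e^3)$, with $J_T>0$ and
$H(DT)\leq C$ a.e., such that
\begin{enumerate}
\item[(a)] $T(u,0)=Z(u,0)$ and $T(u,1)=Z(3u,3)$;
\item[(b)] the set $N$ of zeros of $T$ is non-empty and finite modulo $G$, and
the balls $B(z,r_0)$, $z\in N$, are pairwise disjoint, lie in
$\R^{d-1}\times(0,1)$ and do not meet $\cW$;
\item[(c)] for all large $L$ we have $\{|T|<e^{-L}\}=\bigcup_{z\in N}B(z,e^{-L})$,
and $T$ is an isometry on each of these balls.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the homeomorphism between the boundaries of $[0,1]^2$ and $[0,3]^2$
which sends
\[
(0,0),\ (1,0),\ (1,\tfrac12),\ (1,1),\ (0,1)\quad\text{to}\quad
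(0,0),\ (1,0),\ (3,0),\ (3,3),\ (0,3)
\]
and is affine in between. Coning from the centres extends it to a piecewise
linear homeomorphism $(p,q)\colon[0,1]^2\to[0,3]^2$. Put
\[
\alpha(r\omega,t)=(p(r,t)\omega,q(r,t))\quad\text{for }\|\omega\|=1.
\]
Since $p(r,t)$ is comparable to $r$, this defines a sense-preserving,
piecewise smooth, bi-Lipschitz map of $Q\times[0,1]$ onto $3Q\times[0,3]$. It
satisfies $\alpha(u,0)=(u,0)$ and $\alpha(u,1)=(3u,3)$. It maps
$\partial Q\times[0,\frac12]$ onto $(3Q\setminus\operatorname{int}Q)\times\{0\}$
and $\partial Q\times[\frac12,1]$ onto $\partial(3Q)\times[0,3]$.

For $1\leq\nu(x)\leq e^3$ put $\beta_0(x)=x$ if $\|x'\|\geq1$, and
\[
\beta_0(x)=\Big(x',\ \operatorname{sign}(x_d)\,
\frac{(e^3-\|x'\|)(\nu(x)-1)}{e^3-1}\Big)\quad\text{if }\|x'\|<1.
\]
Let $\beta=\pi\circ\beta_0\circ\pi^{-1}$. This map takes each half of the ring
$\{1\leq|x|\leq e^3\}$ onto the corresponding half of $\overline B(0,e^3)$, and
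on each half it is sense-preserving, piecewise smooth and bi-Lipschitz. It
maps the unit sphere into $\Pi$, and it fixes the points of the ring which lie
on $\Pi$ or on the outer sphere.

On $Q\times[0,1]$ define $T_0=Z\circ\alpha$ where $\alpha$ takes values in
$Q\times[0,3]$, and $T_0=\beta\circ Z\circ\alpha$ elsewhere. As
$Z(\partial Q\times\R)\subset\Pi$, the map $T_0$ is continuous. It
satisfies~(a). Moreover, it maps $\partial Q\times[0,1]$ into $\Pi$, because
$Z\circ\alpha$ maps the lower half of this set into the unit sphere and the
upper half into $\Pi$. Thus $T_0$ extends to $\R^{d-1}\times[0,1]$ by the same
reflections as $Z$. The extension is $G$-invariant, Lipschitz and piecewise
smooth. It satisfies~(a), its image is $\overline B(0,e^3)$, and $J_{T_0}>0$
and $H(DT_0)\leq C$ a.e.

Lipschitz maps take null sets to null sets. So there is $y\in B(0,1)$ such
that every point of $N=T_0^{-1}(y)$ lies in the open slab, outside $\cW$, and
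has a neighbourhood on which $T_0$ is a diffeomorphism. Then $N$ is discrete,
hence finite modulo $G$, and (b) holds for small $r_0$. Compose $T_0$ with a
diffeomorphism which is supported in $B(0,1)$ and sends $y$ to $0$. Finally,
decreasing $r_0$ if necessary, apply Lemma~\ref{straight} with $\lambda=1$ in
one ball $B(z,r_0)$ from each $G$-orbit, and change the map in the other balls
so as to keep it $G$-invariant. The resulting map $T$ has zero set $N$ and is
an isometry near each zero. Now (c) follows by compactness.
\end{proof}

By~\eqref{2b}, Lemma~\ref{straight} applies to $Z$ on every ball of radius at
most $1$ which misses $\cW$, with a constant $\eta$ depending only on $d$. We
fix $L$, depending only on $d$, such that (c) holds and $e^{-L}<\eta r_0$.

Let $b>0$, and let $0=\tau_0<\tau_1<\cdots$ tend to $\infty$, with
$\tau_{j+1}>\tau_j+3^{-j}$. Let $\phi\colon\R\to\R$ be the continuous function
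with $\phi(t)=t+b$ for $t\leq0$ and with slope $3^{j+1}$ on
$[\tau_j,\tau_{j+1}]$. Put
\[
S_j=[\tau_j,\tau_j+3^{-j}]\quad\text{and}\quad
V_j=[\phi(\tau_j)-L,\phi(\tau_j)+3],
\]
and note that $\phi(S_j)\subset V_j$. For $X\subset\R$ let
$\cR(X)=\{x\neq0\colon\log|x|\in X\}$. We call the rings $\cR(S_j)$
\emph{shells}.

Put $\Lambda_j(u,t)=3^j(u,t-\tau_j)$, and $F(u,t)=(\phi'(t)u,\phi(t))$ for
$t\notin\bigcup_jS_j$. Thus $F$ is locally a similarity. Define $f_0(0)=0$ and
\[
f_0(Z(u,t))=
\begin{cases}
Z(F(u,t))&\text{if }t\notin\bigcup_jS_j,\\
e^{\phi(\tau_j)}T(\Lambda_j(u,t))&\text{if }t\in S_j.
\end{cases}
\]
This map is well defined by~\eqref{2a} and continuous by
Lemma~\ref{interp}(a), and $f_0(x)=e^bx$ for $|x|\leq1$. It is quasiregular,
with $H(Df_0)\leq C$ a.e. Outside the shells we have
$\log|f_0(x)|=\phi(\log|x|)$.

We call the sets $Z(\Lambda_j^{-1}B(z,e^{-L}))$, $z\in N$, the \emph{petals}
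of the $j$-th shell. With $R_j=e^{\phi(\tau_j)-L}$, the map $f_0$ takes each of
these petals homeomorphically onto $B(0,R_j)$, and it takes the rest of the
shell into $\cR(V_j)$.

\begin{lemma}\label{uniform}
Suppose that
\begin{equation}\label{3a}
\phi^k(V_j)\cap S_l=\emptyset\quad\text{for all }j,k,l\geq0.
\end{equation}
Then $f_0$ can be changed in the petals so as to give a $K$-uniformly
quasiregular map $f$ of transcendental type, where $K$ depends only on $d$,
such that
\begin{equation}\label{3b}
|\log M(e^t,f)-\phi(t)|\leq3\quad\text{for all }t\in\R.
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{3a}, the intervals $S_{j,k}=\phi^{-k}(S_j)$, where $j,k\geq0$, are
pairwise disjoint and meet none of the $V_l$. In particular, $\phi$ is affine
on $S_{j,k}$ for $k\geq1$. Hence on $\R^{d-1}\times S_{j,k}$ the map
$\Lambda_{j,k}=\Lambda_j\circ F^k$ has the form
\begin{equation}\label{3c}
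\Lambda_{j,k}(u,t)=E_{j,k}\,(u,t-\tau_{j,k}),
\end{equation}
where $\tau_{j,k}=\phi^{-k}(\tau_j)$ and $E_{j,k}$ is a power of $3$. For
$z\in N$ consider the concentric balls
\[
B=\Lambda_{j,k}^{-1}B(z,e^{-L})\quad\text{and}\quad
B^*=\Lambda_{j,k}^{-1}B(z,r_0),
\]
which we say are of \emph{type} $(j,k)$. The balls $B^*$, of all types
together, are pairwise disjoint. They miss $\cW$ and are permuted by $G$. Let
$\cB$ contain one ball $B$ from each $G$-orbit. Then $Z$ is injective on each
$B^*$, and the sets $Z(B^*)$, $B\in\cB$, are pairwise disjoint. Moreover,
\begin{equation}\label{3d}
\begin{gathered}
x\in\textstyle\bigcup_{B\in\cB}Z(B)\text{ if and only if the orbit of $x$ meets}\\
\text{a shell and does so for the first time in a petal.}
\end{gathered}
\end{equation}
This statement is not affected by changing the map inside the shells.

For $B\in\cB$ apply Lemma~\ref{straight} to $Z$ on $B^*$, obtaining $\psi_B$.
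By the choice of $L$, the map $Z\circ\psi_B$ is a similarity on $B$. Put
\[
\Theta=Z\circ\psi_B\circ(Z|_{B^*})^{-1}\quad\text{on }Z(B^*),\ B\in\cB,
\]
and $\Theta(x)=x$ elsewhere. If only finitely many balls are used, this
formula gives a diffeomorphism of $\R^d$ whose derivative and inverse
derivative are bounded by $C$. Passing to the pointwise limit, we see that
$\Theta$ is a sense-preserving $C$-bi-Lipschitz homeomorphism. By construction,
\begin{equation}\label{3e}
\Theta\circ Z\text{ is a similarity on every }B\in\cB.
\end{equation}
The sets $Z(B^*)$ do not meet $\cR(V_j)$. So $\Theta$ fixes $\partial B(0,R_j)$
pointwise and maps $B(0,R_j)$ onto itself. Also, $\Theta(0)=0$. We define
\[
f=\Theta^{-1}\circ f_0\ \text{ in the petals},\qquad f=f_0\ \text{ elsewhere}.
\]
Then $f$ is quasiregular, with $H(Df)\leq C$ a.e. For $t\notin\bigcup_jS_j$ we
have $\log M(e^t,f)=\phi(t)$, and now~\eqref{3b} follows from the maximum
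principle. Since $f$ is unbounded and has arbitrarily large zeros, it is of
transcendental type.

It remains to estimate the dilatation of the iterates. For almost every $x$,
each of the points $x_n=f^n(x)$ lies outside $Z(\cW)\cup\{0\}$ and is a point
where $f$ is differentiable, with $J_f>0$ and $H(Df)\leq C$. Choose $a_n$ with
$Z(a_n)=x_n$ and put
\[
P_n=DZ(a_{n+1})^{-1}\,Df(x_n)\,DZ(a_n).
\]
Then $H(P_n)\leq C$, the value $H(P_n)$ does not depend on the choice of $a_n$
and $a_{n+1}$, and
\begin{equation}\label{3f}
Df^m(x)=DZ(a_m)\,P_{m-1}\cdots P_0\,DZ(a_0)^{-1}.
\end{equation}
If $x_n$ is not in a shell, then $f\circ Z=Z\circ F$ near $a_n$, and so $P_n$
is conformal.

If $x_n$ is in the $j$-th shell but not in a petal, then $x_{n+1}\in\cR(V_j)$,
and by~\eqref{3a} the orbit never meets a shell again. Thus every visit to a
shell, except possibly the last, takes place in a petal.

Suppose now that $x_n$ is in a shell and that at least two more visits to
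shells follow. Then both this visit and the next one take place in petals.
By~\eqref{3d} we may take $a_{n+1}\in B$ for some $B\in\cB$. Near $a_n$ the map
$\Theta\circ f\circ Z=f_0\circ Z$ is a similarity, by Lemma~\ref{interp}(c), and
near $a_{n+1}$ the map $\Theta\circ Z$ is a similarity, by~\eqref{3e}. Hence
\[
P_n=D(\Theta\circ Z)(a_{n+1})^{-1}\,D(\Theta\circ f\circ Z)(a_n)
\]
is conformal.

We conclude that at most two of the $P_n$ fail to be conformal.
By~\eqref{3f}, $H(Df^m(x))\leq C$ for all $m$.
\end{proof}

\section{Proof of the theorems}
Let $c\geq L+5$ be a large constant depending only on $d$, to be fixed in the
proof of Theorem~\ref{thm2}, and put $b=10c$. Let $(m_i)_{i\geq0}$ be a sequence
of non-negative integers, with $m_0\geq1$ and with infinitely many positive
terms. Put $j_0=0$ and $j_{i+1}=j_i+m_i$. We arrange the shells in blocks, the
$i$-th block consisting of those with $j_i\leq j<j_{i+1}$. Define $s_0=0$ and,
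inductively,
\[
s_{i+1}=\phi(s_i-c),\qquad
\tau_j=s_i+2\sum_{j_i\leq l<j}3^{-l}\quad\text{for }j_i\leq j<j_{i+1}.
\]
The intervals $S_j$ of the $i$-th block lie in $[s_i,s_i+3]$. Since
$\phi(t)\geq t+10c$, we have $s_{i+1}\geq s_i+9c$. So the definition is
consistent, and $s_{i+1}$ depends only on $m_0,\dots,m_{i-1}$.

The slope of $\phi$ is at least $1$ everywhere and at least $3$ on
$[0,\infty)$. Therefore
\begin{equation}\label{4a}
\phi([s_i,s_{i+1}-2c])\subset[s_{i+1}+c,s_{i+2}-3c]\quad\text{for }i\geq0.
\end{equation}
Put $\Gamma_i=[s_i+4,s_{i+1}-2c]$. These intervals meet none of the $S_j$, and
\eqref{4a} yields
\begin{equation}\label{4b}
\phi(\Gamma_i)\subset\operatorname{int}\Gamma_{i+1}\quad\text{and}\quad
V_j\subset\Gamma_{i+1}\quad\text{for }j_i\leq j<j_{i+1}.
\end{equation}
Thus~\eqref{3a} holds, and Lemma~\ref{uniform} gives a map $f$ for every
sequence $(m_i)$ as above.

\begin{proof}[Proof of Theorem~\ref{thm1}]
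Suppose that $m_0,\dots,m_{i-1}$ have been chosen. Denote by $\phi_{i,m}$ the
function obtained by taking $m_i=m$ and using no further shells. As
$m\to\infty$ we have $\phi_{i,m}(s_i+4)\to\infty$. Passing from $\phi_{i,m}$ to
$\phi_{i,m+1}$ triples the slope to the right of a point $\tau\geq s_i$. Hence
the two functions agree for $t\leq s_i$, and
\[
\phi_{i,m}(t)\leq\phi_{i,m+1}(t)\leq3\phi_{i,m}(t)\quad\text{for }t\geq0.
\]

Take $m_0=1$ and put $\Psi(t)=\max\{\Phi(e^t)-3,\phi_{0,1}(t)\}$. Then
$\Psi(t)=\Phi(e^t)-3$ for large $t$. For $i\geq1$ let $m_i$ be the largest $m$
such that $\phi_{i,m}\leq\Psi$ on $[0,\infty)$. This number exists since
$\phi_{i,0}=\phi_{i-1,m_{i-1}}\leq\Psi$. The limit function $\phi$ satisfies
$\phi\leq\Psi$, and by the maximality of $m_i$ there is $t\geq s_i$ with
\[
3\phi(t)\geq3\phi_{i,m_i}(t)\geq\phi_{i,m_i+1}(t)>\Psi(t).
\]
As $\Psi(t)/t\to\infty$, the function $\phi$ is not eventually affine, so
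infinitely many $m_i$ are positive. Now~\eqref{1a} follows from~\eqref{3b}.

For the second statement recall that $s_{i+1}$ does not depend on $m_i$. We
can therefore choose $m_i\geq1$ so large that
$\phi_{i,m_i}(s_i+4)\geq\Phi(\exp(s_{i+1}+4))+3$. By~\eqref{3b} we then have
$\log M(e^t,f)\geq\Phi(e^t)$ for $s_i+4\leq t\leq s_{i+1}+4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
We show that the conclusions hold for every sequence $(m_i)$. Let $Y$ be the
set of points whose orbits avoid all the rings $\cR(\Gamma_i)$. By~\eqref{4b},
$Y$ is closed and completely invariant, and $f^n\to\infty$ locally uniformly
outside $Y$. For $x\in\cR(\Gamma_i)$ we have $|f^n(x)|=M^n(|x|,f)$, and thus
\begin{equation}\label{4c}
\R^d\setminus Y\subset A(f)\setminus J(f).
\end{equation}
For $0\leq n\leq\infty$ let $Y_n$ consist of the points of $Y$ whose orbits
visit the shells exactly $n$ times. By~\eqref{4b}, all these visits take place
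in petals.

We first determine $Y_0$. For $i\geq1$ put $\Delta_i=[s_i-2c,s_i+4]$.
By~\eqref{4a} we have $\phi^{-1}(\Delta_{i+1})\subset(s_i-2c,s_i)$, and $\phi$
has slope at least $3$ there. Hence there is exactly one $t_i$ such that
$\phi^k(t_i)\in\Delta_{i+k}$ for all $k\geq0$, and $t_i\in(s_i-2c,s_i)$. For
$i\leq0$ put $t_i=\phi^{-1}(t_{i+1})<0$. Since
$\phi(\Delta_i)\subset\Gamma_i\cup\Delta_{i+1}\cup\Gamma_{i+1}$, the numbers
$t_i$, $i\in\Z$, are the only ones whose $\phi$-orbits avoid all the $\Gamma_i$.
Therefore
\[
Y_0=\{0\}\cup\bigcup_{i\in\Z}\Sigma_i,\quad\text{where }
\Sigma_i=\partial B(0,e^{t_i}).
\]
As $t_{i+1}\geq t_i+1$, we have $\cH^{d-1}(Y_0\cap B(0,R))\leq CR^{d-1}$.

Next let $B\in\cB$ be of type $(j,k)$, where $j_i\leq j<j_{i+1}$. Then
$f^{k+1}$ maps $Z(B)$ homeomorphically onto $B(0,R_j)$, with inverse
\[
g_B=Z\circ\big(e^{\phi(\tau_j)}T\circ\Lambda_{j,k}|_B\big)^{-1}\circ\Theta.
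\]
By~\eqref{2b} and~\eqref{3c}, the Lipschitz constant $\lambda_B$ of $g_B$ is at
most $Ce^{\tau_{j,k}-\phi(\tau_j)}/E_{j,k}$. Put $\rho_B=\exp(s_{i+1}+4)$. Since
$\log R_j\in\Gamma_{i+1}$, we have $\rho_B\leq R_j$ and
$Y\cap B(0,R_j)\subset B(0,\rho_B)$. Together with~\eqref{3d} this gives
\begin{equation}\label{4d}
Y_{n+1}\subset\bigcup_{B\in\cB}g_B\big(Y_n\cap B(0,\rho_B)\big)
\quad\text{for }0\leq n\leq\infty,
\end{equation}
where $\infty+1=\infty$.

The slope of $\phi$ on $[s_i-c,s_i]$ is $3^{j_i}$, and within a block $\phi$
increases by $6$ from one $\tau_j$ to the next. Thus
\[
\phi(\tau_j)=s_{i+1}+3^{j_i}c+6(j-j_i)\geq s_{i+1}+c+j,
\]
and so $\lambda_B\rho_B\leq Ce^{\tau_{j,k}-c-j}/E_{j,k}$. There are at most
$CE_{j,k}^{d-1}$ balls of type $(j,k)$ in $\cB$. If $Z(B)$ meets $B(0,R)$, then
$e^{\tau_{j,k}}\leq R$, and we have $\tau_{j,k+1}\leq\tau_{j,k}-1$. Summing first
over the balls of one type, then over $k$ and then over $j$, we obtain
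\begin{equation}\label{4e}
\sum_{B\in\cB,\ Z(B)\cap B(0,R)\neq\emptyset}(\lambda_B\rho_B)^{d-1}
\leq Ce^{-c}R^{d-1}\leq\frac12R^{d-1}.
\end{equation}
Here $C$ does not depend on $c$, and we now fix $c$ so that the last
inequality holds.

Let $\mu_n=\sup_{R>0}R^{1-d}\,\cH^{d-1}(Y_n\cap B(0,R))$ for finite $n$. Then
$\mu_0\leq C$, and~\eqref{4d} and~\eqref{4e} yield $\mu_{n+1}\leq\mu_n/2$. Define
$\mu_\infty$ in the same way, but with Hausdorff content in place of Hausdorff
measure. Then $\mu_\infty$ is finite and $\mu_\infty\leq\mu_\infty/2$, so that
$\cH^{d-1}(Y_\infty)=0$. Altogether,
\begin{equation}\label{4f}
\cH^{d-1}(Y\cap B(0,R))\leq CR^{d-1}\quad\text{for all }R>0.
\end{equation}

Let $O$ be the set of points which some iterate maps to the fixed point~$0$.
We claim that $Y\subset\overline O$. Fix $i\geq1$. There are arbitrarily large
$k$ for which $\Delta_{i+k}$ contains some $S_j$. For such $j$ and $k$ the
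interval $S_{j,k}$ is within $3^{-k}(2c+4)$ of $t_i$, and $E_{j,k}\geq3^k$. The
points of $Z(\Lambda_{j,k}^{-1}N)$ belong to $O$. Since $N$ is non-empty and
$G$-invariant, they accumulate at every point of $\Sigma_i$ as $k\to\infty$. As
$f$ is open, it follows that $Y_n\subset\overline O$ for all finite $n$.

If $x\in Y_\infty$, then repeated use of~\eqref{4d} gives balls
$B_1,B_2,\dots$ in $\cB$ and points $y_n\in B(0,\rho_{B_n})$ such that
$x=g_{B_1}(y_1)$ and $y_n=g_{B_{n+1}}(y_{n+1})$. The connected set $Z(B_{n+1})$
contains $y_n$ and misses all the spheres $\partial B(0,R_j)$, so it lies in
the domain of $g_{B_n}$. With $\theta=2^{-1/(d-1)}$, the individual terms
of~\eqref{4e} give $\lambda_{B_1}\rho_{B_1}\leq\theta|x|$ and
$\lambda_{B_{n+1}}\rho_{B_{n+1}}\leq\theta\rho_{B_n}$. Hence
\[
|x-g_{B_1}\circ\dots\circ g_{B_n}(0)|
\leq\lambda_{B_1}\cdots\lambda_{B_n}\rho_{B_n}\leq\theta^n|x|.
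\]
This proves the claim.

By~\eqref{4f}, the set $Y$ has no interior points. So every neighbourhood of a
point of $Y$ contains both a point of $O$ and, by~\eqref{4c}, a point of $A(f)$.
In particular, the iterates are not equicontinuous at any point of $Y$.
Using~\eqref{4c} again, we find that
\[
Y=J(f)=\partial A(f)=\partial I(f).
\]
This proves (ii), and (iii) follows from~\eqref{4f} since $\Sigma_i\subset Y$.

The spheres $\Sigma_i$ also show that every component of the Fatou set is
bounded. The component $U_i$ containing $\cR(\Gamma_i)$ lies between $\Sigma_i$
and $\Sigma_{i+1}$ and separates $0$ from $\infty$. Thus the $U_i$ are hollow
and pairwise distinct, and $f(U_i)\subset U_{i+1}$. Every component of the
Fatou set is mapped into some $U_i$ by an iterate, and so it is a wandering
domain. Together with~\eqref{4c} this proves~(i).
\end{proof}

\begin{remark}
If no bound for the iterates is required, then~\eqref{3a} can be dropped and
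the growth can be prescribed much more precisely. Let $\Psi$ be a convex $C^2$
function with $\Psi'\to\infty$ and $\Psi''=o((\Psi')^2)$. For large $j$ we may
choose $\tau_j$ such that $\Psi'(\tau_j)=3^j$, since then
$3^j(\tau_{j+1}-\tau_j)\to\infty$. For large arguments the derivative of
$\Psi\circ\phi^{-1}$ lies between $1/3$ and $1$. Composing $f_0$ with the
corresponding radial quasiconformal map, we obtain a quasiregular map $f$ with
$\log M(r,f)=\Psi(\log r)+O(1)$.
\end{remark}

\begin{remark}
We have not obtained such a two-sided estimate for uniformly quasiregular
maps. Condition~\eqref{3a} requires long ranges of radii without shells, and
for this reason~\eqref{1a} concerns only the upper limit. For example, we do
not know whether for $d\geq3$ there is a uniformly quasiregular map with
$\log M(r,f)\sim(\log r)^2$.
\end{remark}

\end{document}
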